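\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}
\usepackage[a4paper, total={6in, 8in}]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\TL}{{\mathrm{TL}}}
\newcommand{\Ar}{{\mathrm{Ar}}}
\newcommand{\hG}{{\widehat\Gamma}}
\newcommand{\hp}{{\widehat\pi}}
\DeclareMathOperator{\Gal}{Gal}
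\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Finiteness of non-abelian Tate loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a non-abelian analog of the theorem of Cadoret--Tamagawa on Tate classes. Consider a family of smooth varieties over a curve defined over a number field, and fix a rank and an $\ell$-adic coefficient field. On all but finitely many fibers over points of bounded degree, every semisimple arithmetic local system has finite monodromy orbit, and so extends to the total space after a finite \'etale base change. Thus Litt's finiteness theorem holds uniformly on the fibers of bounded degree, and on almost all of them the finite orbit condition in the non-abelian Fixed Part Theorem of Esnault--Kerz is automatic for variations of Hodge structure of geometric origin and given rank. The geometric input is a growth theorem for the gonality which holds for non-linear monodromy actions.
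\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

On a smooth projective variety over a number field, an $\ell$-adic cohomology class is called Tate if its Galois orbit is finite. Suppose that the variety is a fiber of a smooth projective family over a curve. By Deligne's Fixed Part Theorem, the class comes from the total space after a finite \'etale base change exactly when its monodromy orbit is finite. Cadoret and Tamagawa \cite{CT12}, \cite{CT13} showed that this condition is nearly always automatic: among the fibers over points of bounded degree, only finitely many carry a Tate class with infinite monodromy orbit.

In non-abelian cohomology the Hodge classes are the integral polarized variations of Hodge structure, and the Tate classes are the arithmetic $\ell$-adic local systems. Esnault and Kerz \cite{EK24} prove the Fixed Part Theorem for the former, and name an arithmetic variant of non-abelian Hodge loci as their motivation. The purpose of this article is to prove the theorem of Cadoret--Tamagawa for the latter.

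\smallskip

We first fix the terminology. Let $k\subset\C$ be a number field with algebraic closure $\bar k\subset\C$, and let $S$ be a smooth, geometrically connected, quasi-projective $k$-variety. A morphism $f\colon X\to S$ is {\it good} if $X$ is the complement of a relative normal crossings divisor in a smooth projective $S$-scheme with geometrically connected fibers. Throughout we make the following assumption.

\smallskip\noindent
{\bf Ass:} $f\colon X\to S$ is good and $S(\C)$ is an Artin $K\pi1$, i.e.\ it is aspherical and its fundamental group is a successive extension of finitely generated free groups.
\smallskip

The condition on $S$ holds for every affine curve. Fix a prime $\ell$, a finite extension $E$ of $\Q_\ell$ and an integer $r\ge1$. Let $s\in S$ be a closed point and $\bar s\in S(\bar k)$ a point above it. The {\it degree} of $s$ is $[k(s):k]$. Two groups act on the isomorphism classes of \'etale $E$-local systems on $X_{\bar s}$. The orbit under $\pi_1(S(\C),\bar s)$ is the {\it monodromy orbit}. A local system is {\it arithmetic} if its orbit under $\Gal(\bar k/k(s))$ is finite. Semisimple local systems of geometric origin are arithmetic, see \cite[Sec.~3.1]{Lit21}.

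We write $\Ar(s)$ for the set of isomorphism classes of semisimple arithmetic $E$-local systems of rank $r$ on $X_{\bar s}$. The {\it non-abelian Tate locus} is
\[
\TL=\TL(f,r,E)=\{\,s\in S \text{ closed}\mid \text{some element of $\Ar(s)$ has infinite monodromy orbit}\,\}.
\]
Our main result is the following theorem. It is proved, as are the other results on $f$ stated below, in Section~\ref{sec:proof}.

\begin{thm}\label{thm:main}
Let $f\colon X\to S$ fulfill {\bf Ass} with $S$ a curve, and let $d\ge1$. Then $\TL(f,r,E)$ contains only finitely many points of degree at most $d$. Moreover, the following holds:
\begin{itemize}
\item[i)] there are a connected finite \'etale cover $S'\to S$, a finite extension $E'$ of $E$ and finitely many $E'$-local systems on $X\times_SS'$ such that, for every closed point $s\notin\TL$ and every lift of $\bar s$ to $S'$, their restrictions to $X_{\bar s}$ are precisely the $\mathbb L_s\otimes_EE'$ with $\mathbb L_s\in\Ar(s)$;
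\item[ii)] the sets $\Ar(s)$ with $s$ of degree at most $d$ have bounded cardinality, and up to parallel transport their union is finite;
\item[iii)] for every $m$ there is an $n$ with the following property. If $s$ has degree at most $d$ and the character of a rank $r$ $E$-local system on $X_{\bar s}$ is $\Gal(\bar k/k(s))$-invariant modulo $\ell^n$, then it is congruent modulo $\ell^m$ to the character of an element of $\Ar(s)$.
\end{itemize}
\end{thm}

There is no hypothesis on the monodromy of $f$, on the residual representations, or on the local monodromy along the boundary. The finiteness of a single set $\Ar(s)$ is a theorem of Litt \cite[Cor.~1.1.5]{Lit21}, and ii) makes it uniform in the family. For $r=1$, part iii) amounts to a uniform bound for the Galois invariants in $H^1(X_{\bar s},\Q_\ell/\Z_\ell)$, which follows from \cite{CT13}.

Over a base of any dimension we obtain a form of Hilbert irreducibility. Its abelian model is due to Serre \cite[10.6]{Ser89}.

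\begin{thm}\label{thm:thin}
Let $f\colon X\to S$ fulfill {\bf Ass}. Then $\TL\cap S(k)$ is thin: it lies in the union of the images of the sets $S_i(k)$ for finitely many connected finite \'etale covers $S_i\to S$ of degree $>1$.
\end{thm}

The proof of Theorem~\ref{thm:main} starts as in \cite{CT13}. Infinitely many points in $\TL$ give a sequence of local systems, which we may assume to converge $\ell$-adically. The limit defines a tower of covers of $S$, whose gonality is bounded by a theorem of Faltings and Frey. Here Cadoret and Tamagawa use that the monodromy group is an $\ell$-adic Lie group with perfect Lie algebra. We have instead a group of polynomial automorphisms of the character variety, and we proceed in three steps. First, bounded gonality forces the random walk on this group, restricted to the orbit of the limit, to be recurrent, so the group acts on that orbit through a virtually abelian group. Second, Frobenius weights exclude infinite abelian orbits. Third, the limit having finite orbit, we pass to its tangent space, where the action is linear and we reach a contradiction.

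\begin{rmk}
Theorem~\ref{thm:main} fails without semisimplicity. Let $C$ be an elliptic curve over $k$ and $Q\in C(k)$ a point of infinite order. Take $S=C\setminus\{0,Q\}$ and $X_s=C\setminus\{0,Q,s\}$. For $s=nQ$, $n\ge2$, there is a function with divisor $(s)-n(Q)+(n-1)(0)$. Its Kummer class $c$ defines a unipotent arithmetic local system of rank two, whose isomorphism class determines the line $\Q_\ell\, c$. Moving $s$ along a loop adds to $c$, up to sign, the class in $H^1(C(\C),\Z)$ dual to the loop. So the monodromy orbit is infinite.
\end{rmk}

The first step has nothing to do with local systems. For a connected complex curve $S$ and a finite transitive $\pi_1(S)$-set $\Omega$, let $S_\Omega\to S$ be the associated cover and $\gon(S_\Omega)$ the gonality of its smooth compactification. The next theorem is shown in Section~\ref{sec:gon}.

\begin{thm}\label{thm:gon}
Let $S$ be a smooth connected complex algebraic curve, $\Gamma=\pi_1(S)$, and $\hG$ its profinite completion. Let $\Gamma$ act by $R$-automorphisms on a separated scheme $M$ of finite type over a ring $R$, and let $x\in M(R)$. Assume that we are in one of the following situations:
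\begin{itemize}
\item[a)] $R=E$, the action of $\Gamma$ on the $\ell$-adic closure of $\Gamma x$ extends to a continuous transitive action of $\hG$, and $\Omega_n=\hG/H_n$ for a decreasing sequence of open subgroups $H_n$ whose intersection is the stabilizer of $x$;
\item[b)] $R=\sO_F[1/N]$ for a number field $F$, and $\Omega_n$ is the orbit of $x$ modulo $\mathfrak p_n$, where the $\mathfrak p_n$ are distinct maximal ideals.
\end{itemize}
Then either $\Gamma$ acts on $\Gamma x$ through a virtually abelian group, or $\gon(S_{\Omega_n})\to\infty$.
\end{thm}

Together with the second step it yields an arithmetic Fixed Part Theorem. The equivalence of 1) and 2) below rests on the extension result \cite[Prop.~B.2]{EK24}. The new conditions are 3) and 4).

\begin{thm}\label{thm:fixed}
Let $f\colon X\to S$ fulfill {\bf Ass}, let $s$ be a closed point and $\mathbb L_s\in\Ar(s)$. The following conditions are equivalent:
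\begin{itemize}
\item[1)] the monodromy orbit of $\mathbb L_s$ is finite;
\item[2)] after a finite extension of $E$, $\mathbb L_s$ extends to a local system on the $k$-scheme $X\times_SS'$ for a pointed finite \'etale cover $S'\to S$;
\item[3)] $\pi_1(S(\C),\bar s)$ acts on the monodromy orbit through a virtually abelian group.
\end{itemize}
If $S$ is a curve, they are also equivalent to:
\begin{itemize}
\item[4)] the covers of $S(\C)$ defined by the monodromy orbits of the character of $\mathbb L_s$ modulo $\ell^n$, $n\ge1$, have bounded gonality.
\end{itemize}
\end{thm}

We give two applications of Theorem~\ref{thm:main}. The first one uses the non-abelian Fixed Part Theorem \cite[Thm.~1.1]{EK24}, the second one a theorem of Landesman--Litt \cite{LL24}.

\begin{cor}\label{cor}
Let $f\colon X\to S$ fulfill {\bf Ass} with $S$ a curve, and let $r,d\ge1$. For all but finitely many closed points $s$ of degree at most $d$ the following holds:
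\begin{itemize}
\item[i)] for every smooth projective morphism $h\colon Y\to X_{\bar s}$ and every $i$, each rank $r$ subvariation of Hodge structure of $R^ih_*\Q$ extends to a polarized variation of Hodge structure on $X(\C)$ after a finite \'etale base change of $S(\C)$;
\item[ii)] if $f$ is a family of possibly punctured curves of genus $g$ whose monodromy has finite index in the mapping class group, and if $r<\sqrt{g+1}$, then every element of $\Ar(s)$ has finite image.
\end{itemize}
\end{cor}

The Hodge theoretic counterpart of Theorem~\ref{thm:main} is Simpson's conjecture that the non-abelian Hodge locus is algebraic \cite[Conj.~12.3]{Sim97}, together with Deligne's question on finiteness in families \cite[Question~3.13]{Del87}. Engel and Tayou \cite{ET23} settle both for $\Q$-anisotropic monodromy. Theorem~\ref{thm:main} gives the finiteness asked for by Deligne with no condition on the monodromy, for local systems of geometric origin on the fibers of bounded degree of a one-parameter family. It is not a formal consequence of Simpson's conjecture, even if one grants that semisimple arithmetic local systems are of geometric origin, because number fields of unbounded degree embed into $E$. On the other hand, our method needs the bound on the degree. We do not know whether $\TL$ itself is finite when $S$ is a curve.

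For linear actions, the growth of the gonality is due to Cadoret--Tamagawa \cite{CT13} in situation a), and to Ellenberg--Hall--Kowalski \cite{EHK12} in situation b), under semisimplicity or perfectness hypotheses. The latter authors combine the Li--Yau inequality for the first eigenvalue with expansion in finite linear groups. We use instead Korevaar's inequality \cite{Kor93} for all eigenvalues, and need no expansion. The passage to a recurrent limit is modelled on the theorem of Benjamini--Schramm on planar graphs \cite{BS01}; for a spectral approach to that theorem see \cite{Ben26}. The use of weights and of $\ell$-adic dynamics on a single fiber follows Litt \cite{Lit21}.

\section{Fundamental groups and points of bounded degree}\label{sec:groups}

In this section we set up the group theory and recall what we need from arithmetic geometry.

\subsection{Notation}\label{ss:notation}
Fix $b\in S(\bar k)$. Put
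\[
\Gamma=\pi_1(S(\C),b),\qquad \Pi=\pi_1^{\text{\'et}}(S,b),\qquad \pi=\pi_1(X_b(\C)),\qquad G_k=\Gal(\bar k/k).
\]
The groups $\Gamma$ and $\pi$ are finitely generated, and there are exact sequences
\[
1\to\hG\to\Pi\to G_k\to1,\qquad 1\to\hp\to\pi_1^{\text{\'et}}(X)\to\Pi\to1 .
\]
Exactness on the left in the second one follows from {\bf Ass} by \cite[Prop.~2.5]{EK24}. So $\Pi$ acts on $\hp$ by outer automorphisms, extending the outer action of $\Gamma$ on $\pi$.

An open subgroup $H\subset\Pi$ defines a connected finite \'etale cover $S_H\to S$. There are countably many of them. A closed point $s$, together with a path from $\bar s$ to $b$ in $S(\C)$, defines a decomposition group $\Pi_s\subset\Pi$ isomorphic to $\Gal(\bar k/k(s))$. It also identifies $\pi_1^{\text{\'et}}(X_{\bar s})$ with $\hp$, compatibly with the outer actions of $\Pi_s$. We fix one such choice for each $s$. If $\Pi_s\subset H$, then $s$ lifts to a point of $S_H$ with the same residue field. Stabilizers denoted by $\Stab$ are taken in $\Pi$.

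Since $\hG$ is topologically finitely generated, each of its open subgroups contains an open subgroup which is characteristic in $\hG$, hence normal in $\Pi$. We also note that a closed subgroup of $\Pi$ is open as soon as it contains an open subgroup of $\hG$ and has open image in $G_k$.

\subsection{Frobenius elements}
Fix an isomorphism $\iota\colon\overline E\cong\C$. The {\it modulus} of $\alpha\in\overline E$ is $|\iota(\alpha)|$. A {\it Frobenius element} at a finite place $v$ of $k(s)$ is an element of $\Pi_s$ which lies in a decomposition group at $v$ and lifts the geometric Frobenius. A property holds for {\it almost all Frobenius elements} if, for each closed point $s$, it holds for the Frobenius elements at all but finitely many places of $k(s)$.

\begin{lem}\label{lem:frob}
The following holds:
\begin{itemize}
\item[i)] a property of almost all Frobenius elements holds on a dense subset of $\Pi$;
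\item[ii)] let $\Gamma'\subset\hG$ be an open subgroup which is normal in $\Pi$. For almost all Frobenius elements $\sigma$, the eigenvalues of conjugation by $\sigma$ on $H_1(\Gamma',\Z_\ell)\otimes\Q_\ell$ have modulus $<1$.
\end{itemize}
\end{lem}

\begin{proof}
Let $H\subset\Pi$ be open and normal. Choose a generically finite dominant map from an open subset of $S$ to an affine space, and apply Hilbert's irreducibility theorem to its composite with $S_H\to S$. This gives a closed point $s$ for which $\Pi_s\to\Pi/H$ is onto. By Chebotarev's theorem every coset of $H$ contains Frobenius elements at infinitely many places of $k(s)$. This shows i).

For ii) write $\Gamma'=H\cap\hG$ with $H$ open, and let $k'\subset\bar k$ be the field of constants of $S_H$. A power of $\sigma$ lies in $H$. The $H$-module $H_1(\Gamma',\Z_\ell)\otimes\Q_\ell$ is dual to $H^1(S_H\otimes_{k'}\bar k,\Q_\ell)$, which has weights $1$ and $2$ at almost all places.
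\end{proof}

\subsection{Accessible subgroups}
In this subsection $S$ is a curve. We call a closed subgroup $H\subset\Pi$ {\it accessible} if there is an integer $d$ such that, for every open subgroup $H'\supset H$, the curve $S_{H'}$ has infinitely many closed points of degree at most $d$ over $k$. A closed subgroup containing an accessible one is accessible.

\begin{lem}\label{lem:limit}
Let $\Pi$ act continuously by isometries on a normed $E$-vector space, and let $y_n\to y$ in this space. Assume that there are distinct closed points $s_n$ of bounded degree with
\[
\sup_{g\in\Pi_{s_n}}\|gy_n-y_n\|\longrightarrow0 .
\]
Then $\Stab(y)$ is accessible.
\end{lem}

\begin{proof}
Let $H'\supset\Stab(y)$ be open. On the compact set $\Pi\setminus H'$ the function $\|gy-y\|$ has a positive lower bound. Its supremum on $\Pi_{s_n}$ tends to $0$. So $\Pi_{s_n}\subset H'$ for large $n$, and these points $s_n$ lift to $S_{H'}$.
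\end{proof}

We use the following consequence of Faltings' theorem \cite{Fal91}, due to Frey \cite[Prop.~2]{Fre94}: a smooth geometrically connected curve over a number field with infinitely many closed points of degree at most $d$ has geometric gonality at most $2d$.

\begin{prop}\label{prop:access}
Let $H\subset\Pi$ be accessible. Then its image in $G_k$ is open, and $H\cap\hG$ is the intersection of a decreasing sequence of open subgroups of $\hG$ whose associated covers of $S(\C)$ have bounded gonality.
\end{prop}

\begin{proof}
Write $H=\bigcap_nH_n$ with $H_n$ open and decreasing. The field of constants $k_n$ of $S_{H_n}$ has degree at most $d$ over $k$. So the image of $H_n$ in $G_k$ has index at most $d$. By compactness the image of $H$ is the intersection of these images, so it has index at most $d$ as well. The cover attached to $H_n\cap\hG$ is $S_{H_n}\otimes_{k_n}\C$, and its gonality is at most $2d$.
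\end{proof}

\section{Growth of the gonality}\label{sec:gon}

In this section we prove Theorem~\ref{thm:gon}, whose notation we keep. Fix a finite, non-empty, symmetric generating set $\Delta\subset\Gamma$, and put
\[
P=\frac12\Big(1+\frac1{|\Delta|}\sum_{\gamma\in\Delta}\gamma\Big)\in\R[\Gamma],\qquad P^m=\sum_{\gamma\in\Gamma}p_m(\gamma)\,\gamma .
\]
The link with the gonality is the following estimate, which is proved in Appendix~\ref{app:kor}.

\begin{prop}\label{prop:return}
There is a constant $c>0$, depending only on $S$ and $\Delta$, such that for every finite transitive $\Gamma$-set $\Omega$ and every $m\ge1$
\[
\sum_{\gamma\in\Gamma}p_m(\gamma)\frac{|\Omega^\gamma|}{|\Omega|}\ \ge\ \frac{c}{m\cdot\gon(S_\Omega)} .
\]
\end{prop}

We also need two facts on random walks. Recurrence of connected graphs of bounded degree is invariant under quasi-isometry \cite[Thm.~3.10]{Woe00}. By a theorem of Varopoulos, a finitely generated group with a recurrent Cayley graph contains $\Z^a$ with finite index for some $a\le2$ \cite[Thm.~3.24]{Woe00}.

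\begin{proof}[Proof of Theorem~\ref{thm:gon}]
Assume that the gonality does not tend to infinity. After passing to a subsequence it is bounded. Let $Z\subset M$ be the Zariski closure of $\Gamma x$ with its reduced structure, and let $Z^\gamma\subset Z$ be the closed subscheme of fixed points of $\gamma\in\Gamma$.

We define a $\Gamma$-invariant, finitely additive probability measure $\mu$ on the constructible subsets of $Z$. In case a), it is induced by the $\hG$-invariant probability measure on $\hG x=\varprojlim\Omega_n$. The preimages of the sets $\Omega_n^\gamma$ decrease to $(\hG x)^\gamma$, so $|\Omega_n^\gamma|/|\Omega_n|$ tends to $\mu(Z^\gamma)$. In case b), $\mu(Y)$ is the limit of $|\Omega_n\cap Y|/|\Omega_n|$ along a fixed non-principal ultrafilter. In both cases Proposition~\ref{prop:return} gives a constant $c'>0$ with
\begin{equation}\label{eq:limit}
\sum_{\gamma\in\Gamma}p_m(\gamma)\,\mu(Z^\gamma)\ge\frac{c'}m\qquad\text{for all }m\ge1 .
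\end{equation}

We claim that $\Gamma$ permutes the irreducible components of $Z$ transitively, and that a closed subset of positive measure contains one of them. As $Z$ is noetherian, such a subset contains a closed subset $W$ of positive measure which is minimal with this property. Then $W$ is irreducible, and two distinct translates of $W$ meet in a set of measure zero. So $W$ has finitely many translates, and their union $\Gamma W$ is closed. In case a), $\Gamma W$ meets $\hG x$, in which every $\Gamma$-orbit is dense. In case b), $\Gamma W$ contains the reduction of $x$ modulo infinitely many $\mathfrak p_n$. In both cases $\Gamma W$ contains $x$. Hence $\Gamma W=Z$, and the claim follows.

Let $Z_1,\dots,Z_t$ be the irreducible components. Let $\Gamma_i\subset\Gamma$ be the stabilizer of $Z_i$, and $N_i\subset\Gamma_i$ the normal subgroup acting trivially on $Z_i$. By the claim, $\mu(Z^\gamma)=0$ unless $\gamma$ lies in some $N_i$. Summing \eqref{eq:limit} over $m$ we find an index $i$ with
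\[
\sum_{m\ge1}\ \sum_{\gamma\in N_i}p_m(\gamma)=\infty .
\]
This says that the Schreier graph $\Gamma/N_i$ is recurrent. The group $\Gamma_i/N_i$ acts on this graph by right translations, freely and with finitely many orbits. So its Cayley graph is quasi-isometric to $\Gamma/N_i$, and $\Gamma_i/N_i$ is virtually abelian. By transitivity this holds for all $i$. The group $(\bigcap_i\Gamma_i)/(\bigcap_iN_i)$ embeds into $\prod_i\Gamma_i/N_i$. Thus $\Gamma$ acts on $Z$, and so on $\Gamma x$, through a virtually abelian group.
\end{proof}

\section{The abelian case}\label{sec:linear}

In this section we deduce the statement on linear representations that we shall apply to tangent spaces. It can also be derived from \cite{CT13}. The proof below is the pattern for the non-abelian case.

\begin{prop}\label{prop:linear}
Let $S$ be a curve and $T$ a finite dimensional continuous $E$-representation of $\Pi$. Assume that some $\sigma\in\Pi$ has no root of unity among its eigenvalues on $T$. Then no non-zero vector of $T$ has an accessible stabilizer.
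\end{prop}

\begin{proof}
Let $\tau\ne0$ have an accessible stabilizer. Let $W$ be a simple quotient of the subrepresentation generated by $\tau$. The image $w\in W$ of $\tau$ is non-zero and has an accessible stabilizer. By Proposition~\ref{prop:access} and Theorem~\ref{thm:gon}, applied to the affine space of $W$, there is an open subgroup $\Gamma'\subset\hG$, normal in $\Pi$, whose commutator subgroup fixes $w$. The fixed space of this commutator subgroup is $\Pi$-stable, so it equals $W$.

By Clifford's theorem $\Gamma'$ acts semisimply. So $W\otimes\overline E$ is a sum of characters of $\Gamma'$, which are permuted by $\Pi$. The logarithm of such a character is a linear form on $H_1(\Gamma',\Z_\ell)$ with finite $\Pi$-orbit. It vanishes by Lemma~\ref{lem:frob}~ii). Hence $\hG$ acts on $W$ through a finite group. As $\Stab(w)$ has open image in $G_k$, it is open in $\Pi$. So a power of $\sigma$ fixes $w$, a contradiction.
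\end{proof}

\section{The action on characters}\label{sec:char}

In this section $S$ has any dimension. We study the action of $\Pi$ on the set of all semisimple local systems of rank $r$. We work with characters, which lets us treat reducible representations along with the others.

\subsection{Differences of characters}
Let $\sO\subset E$ be the ring of integers. Let $\sC$ be the Banach space of continuous class functions $\hp\to E$ with the supremum norm. The group $\Pi$ acts on $\sC$ continuously and by linear isometries. Let $\sM\subset\sC$ be the set of characters of continuous representations $\hp\to\GL_r(\sO)$. It is a continuous image of $\Hom(\pi,\GL_r(\sO))$, so it is compact. It is in bijection with the set of isomorphism classes of semisimple $E$-local systems of rank $r$ on $X_b$. Under this bijection $\Ar(s)$ is the set of points with finite $\Pi_s$-orbit.

Let $A$ be the ring of $\GL_r$-invariant functions on the $\Z$-scheme $\Hom(\pi,\GL_r)$, and let $M=\Spec A$. The ring $A$ is finitely generated \cite{Ses77}, and the $\Q$-algebra $A\otimes\Q$ is generated by the trace functions $\tr_g$, $g\in\pi$ \cite{Pro76}. The group $\Gamma$ acts on $M$, and we get a continuous $\Gamma$-equivariant injection $\sM\hookrightarrow M(\sO)\subset M(E)$. In particular, if $S$ is a curve, Theorem~\ref{thm:gon}~a) applies to each $\chi\in\sM$.

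Consider the set of normalized differences
\[
\sD=\Big\{\frac{\chi'-\chi}a\ \Big|\ \chi,\chi'\in\sM,\ a\in E^\times,\ |a|=\|\chi'-\chi\|\Big\}.
\]
It lies in the unit sphere of $\sC$.

\begin{lem}\label{lem:compact}
The set $\sD$ is relatively compact in $\sC$.
\end{lem}

\begin{proof}
Consider a sequence $(\chi'_n-\chi_n)/a_n$ in $\sD$. We may assume that $\chi_n\to\chi$ and $\chi_n'\to\chi'$. If $\chi\ne\chi'$, a subsequence of $(a_n)$ converges in $E^\times$ and we are done. So let $\chi=\chi'$.

Choose generators $f_1,\dots,f_N$ of $A$, and let $x_n,x_n',x\in\sO^N$ be their values at $\chi_n,\chi_n',\chi$. Choose $b_n\in E^\times$ with $|b_n|=|x'_n-x_n|$ in the maximum norm. We may assume that $v_n=(x'_n-x_n)/b_n$ converges to a vector $v\ne0$. For any polynomial $F$ with coefficients in $\Z$, Taylor's formula gives
\[
\Big|\frac{F(x_n')-F(x_n)}{b_n}-dF_x(v)\Big|\le\max\big(|b_n|,\,|x_n-x|,\,|v_n-v|\big).
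\]
The right side does not depend on $F$ and tends to $0$. So $\partial(h)=\lim_n(h(\chi'_n)-h(\chi_n))/b_n$ exists uniformly in $h\in A$. It defines a derivation $\partial\colon A\to E$ at $\chi$, which is non-zero since $v\neq0$. As the traces generate $A\otimes\Q$, we have $\partial(\tr_g)\ne0$ for some $g\in\pi$.

Therefore $(\chi'_n-\chi_n)/b_n$ converges uniformly on $\pi$, hence on $\hp$, to a non-zero function. In particular $|b_n/a_n|$ is eventually constant, and a subsequence of $(b_n/a_n)$ converges.
\end{proof}

By Lemma~\ref{lem:compact}, finitely many balls of radius $|\ell|^2$ cover $\sD$. So there is an open normal subgroup $\Pi_1\subset\Pi$, which we fix, such that
\begin{equation}\label{eq:Pi1}
\|u\delta-\delta\|\le|\ell|^2\,\|\delta\|\qquad\text{for all }u\in\Pi_1\text{ and }\delta=\chi'-\chi\text{ with }\chi,\chi'\in\sM .
\end{equation}
The next lemma, as well as Lemma~\ref{lem:deriv} below, is a form of the principle that an $\ell$-adic analytic map close to the identity lies on a flow, see \cite{Poo14} and \cite{Lit21}.

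\begin{lem}\label{lem:periodic}
For $u\in\Pi_1$, $\chi\in\sM$ and $m\ge1$ we have $\|u^m\chi-\chi\|=|m|\cdot\|u\chi-\chi\|$. In particular, if $\chi$ has finite orbit under a subgroup $H\subset\Pi$, then it is fixed by $H\cap\Pi_1$.
\end{lem}

\begin{proof}
We may assume that $m$ is prime, so $|m|\ge|\ell|$. Put $\delta=u\chi-\chi$. Then $u^m\chi-\chi=\sum_{i=0}^{m-1}u^i\delta$, which by \eqref{eq:Pi1} differs from $m\delta$ by an element of norm at most $|\ell|^2\|\delta\|$.
\end{proof}

\subsection{The tangent space}
The character $t$ of a representation of rank $r$ satisfies the Frobenius identity
\begin{equation}\label{eq:frob}
\sum_{w\in\mathfrak S_{r+1}}\mathrm{sgn}(w)\prod_{(i_1\dots i_j)\text{ cycle of }w}t(g_{i_1}\cdots g_{i_j})=0\qquad\text{for all }g_1,\dots,g_{r+1}\in\hp ,
\end{equation}
see \cite{Pro76}. For $\chi\in\sM$ we define $T_\chi\subset\sC$ as the set of those $\tau$ for which $t=\chi+\varepsilon\tau$ satisfies \eqref{eq:frob} in $E[\varepsilon]/(\varepsilon^2)$. It is a linear subspace, stable under $\Stab(\chi)$. Subtracting the identities for $\chi_n$ and for $\chi$ shows that
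\begin{equation}\label{eq:tangent}
\chi_n\in\sM,\quad a_n\in E^\times,\quad a_n\to0,\quad\frac{\chi_n-\chi}{a_n}\to\tau\qquad\Longrightarrow\qquad\tau\in T_\chi .
\end{equation}
The following proposition is proved in Appendix~\ref{app:weights}.

\begin{prop}\label{prop:weights}
The spaces $T_\chi$ are finite dimensional. Almost all Frobenius elements $\sigma$ have the following property: if $n\ge1$ and $\chi\in\sM$ is fixed by $\sigma^n$, then the eigenvalues of $\sigma^n$ on $T_\chi$ have modulus $>1$.
\end{prop}

It matters that the excluded places do not depend on $\chi$. As a first consequence we recover Litt's theorem.

\begin{cor}\label{cor:litt}
For every closed point $s$ the set $\Ar(s)$ is finite.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:periodic}, $\Ar(s)$ is the set of fixed points of $\Pi_s\cap\Pi_1$, so it is compact. If $\chi$ were a non-isolated point, Lemma~\ref{lem:compact} and \eqref{eq:tangent} would give a non-zero vector of $T_\chi$ fixed by $\Pi_s\cap\Pi_1$. This contradicts Proposition~\ref{prop:weights}.
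\end{proof}

\subsection{Abelian orbits}

\begin{lem}\label{lem:deriv}
Let $\Gamma'\subset\hG\cap\Pi_1$ be open in $\hG$ and normal in $\Pi$. Let $\chi\in\sM$ and assume that $\Gamma'$ acts on $\Gamma'\chi$ through an abelian group. Then
\[
\partial_\chi(u)=\lim_{n\to\infty}\ell^{-n}\big(u^{\ell^n}\chi-\chi\big)
\]
defines a continuous homomorphism $\partial_\chi\colon\Gamma'\to T_\chi$. It satisfies $\|\partial_\chi(u)\|=\|u\chi-\chi\|$, and $\partial_\chi(huh^{-1})=h\,\partial_\chi(u)$ for $h\in\Stab(\chi)$.
\end{lem}

\begin{proof}
Put $u_n=u^{\ell^n}$ and $\delta_n=\ell^{-n}(u_n\chi-\chi)$. By Lemma~\ref{lem:periodic} we have $\|\delta_n\|=\|\delta_0\|$, and $u_n$ tends to the identity pointwise on $\sM$, hence pointwise on $\sD$. The $u_n$ are isometries, so by Lemma~\ref{lem:compact} the numbers $\epsilon_n=\sup_{\delta\in\sD}\|u_n\delta-\delta\|$ tend to $0$. Now
\[
\|\delta_{n+1}-\delta_n\|=\Big\|\ell^{-1}\sum_{i=0}^{\ell-1}(u_n^i\delta_n-\delta_n)\Big\|\le|\ell|^{-1}\epsilon_n\|\delta_0\| .
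\]
So the limit exists and has norm $\|\delta_0\|$. It lies in $T_\chi$ by \eqref{eq:tangent}. For $u,v\in\Gamma'$ the commutativity gives
\[
(uv)^{\ell^n}\chi-\chi=u_n(v^{\ell^n}\chi-\chi)+(u_n\chi-\chi).
\]
Dividing by $\ell^n$ and using $\epsilon_n\to0$ we see that $\partial_\chi$ is additive. Continuity follows from the formula for the norm, and equivariance from the definition.
\end{proof}

The next proposition plays the role which the perfectness of the Lie algebra has in \cite{CT13}. We do not assume $\chi$ to be arithmetic at any point of $S$. So the proof has to find a point of the orbit which is fixed by a Frobenius element.

\begin{prop}\label{prop:abelian}
Let $\chi\in\sM$. Assume that $\Stab(\chi)$ has open image in $G_k$ and that $\Gamma$ acts on $\Gamma\chi$ through a virtually abelian group. Then the orbit $\Pi\chi$ is finite.
\end{prop}

\begin{proof}
By density, an open subgroup of $\hG$ acts on $\hG\chi$ through an abelian group. Inside it choose $\Gamma'$ as in Lemma~\ref{lem:deriv}. It suffices to show that $\Gamma'$ fixes $\chi$. Assume that it does not.

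The compact subgroup $\Lambda=\partial_\chi(\Gamma')$ of $T_\chi$ is a free $\Z_\ell$-module of finite rank. By the formula for the norm, $u\chi\mapsto\partial_\chi(u)$ is a homeomorphism $\Gamma'\chi\to\Lambda$. The group $G=\Gamma'\cdot\Stab(\chi)$ is open in $\Pi$ and preserves $\Gamma'\chi$. An element $uh$, with $u\in\Gamma'$ and $h\in\Stab(\chi)$, acts on $\Lambda$ by
\[
a\longmapsto\partial_\chi(u)+h(a).
\]
So $G$ acts continuously by affine maps. The linear part is induced by conjugation on $H_1(\Gamma',\Z_\ell)$, of which $\Lambda$ is a quotient.

Let $\Phi\subset\Pi$ be the set of Frobenius elements with the properties of Lemma~\ref{lem:frob}~ii) and Proposition~\ref{prop:weights}. It is dense by Lemma~\ref{lem:frob}~i). Pick an element $uh\in\Phi\cap G$. Then $1$ is not an eigenvalue of $h$ on $\Lambda$, so $(1-h)\Lambda\supset\ell^e\Lambda$ for some $e$. Now pick $\sigma\in\Phi\cap G$ so close to $h$ that it acts by $a\mapsto a_0+L(a)$ with
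\[
a_0\in\ell^e\Lambda,\qquad L-h\in\ell^{e+1}\End(\Lambda).
\]
Then $(1-h)^{-1}(1-L)\in1+\ell\End(\Lambda)$, so $(1-L)\Lambda=(1-h)\Lambda$ contains $a_0$. Thus $\sigma$ has a fixed point $\chi'\in\Gamma'\chi$.

Since $\Gamma'$ does not fix $\chi'$, Lemma~\ref{lem:deriv} applied to $\chi'$ gives a non-zero $\sigma$-equivariant linear map
\[
H_1(\Gamma',\Z_\ell)\otimes E\to T_{\chi'} .
\]
The eigenvalues of $\sigma$ have modulus $<1$ on the source and $>1$ on the target. This is a contradiction.
\end{proof}

\begin{cor}\label{cor:access}
Let $S$ be a curve. If $\chi\in\sM$ has an accessible stabilizer, then $\Pi\chi$ is finite.
\end{cor}

\begin{proof}
By Proposition~\ref{prop:access} and Theorem~\ref{thm:gon}~a), the hypotheses of Proposition~\ref{prop:abelian} hold.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{Setting}\label{ss:setting}
Let $f\colon X\to S$ fulfill {\bf Ass}. Let $\sM_0\subset\sM$ be the set of points with finite $\Pi$-orbit. For every closed point $s$ we have $\sM_0\subset\Ar(s)$, so $\sM_0$ is finite by Corollary~\ref{cor:litt}. An element of $\Ar(s)$ has finite monodromy orbit if and only if it lies in $\sM_0$, by the last remark of Subsection~\ref{ss:notation}. So
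\begin{equation}\label{eq:TL}
s\in\TL\quad\Longleftrightarrow\quad\Ar(s)\ne\sM_0 .
\end{equation}

\begin{lem}\label{lem:extend}
Let $\chi\in\sM_0$. After a finite extension of $E$, the semisimple representation of $\hp$ with character $\chi$ extends to a continuous representation of $\pi_1^{\text{\rm\'et}}(X\times_SS_H)$ for some open subgroup $H\subset\Pi$.
\end{lem}

\begin{proof}
We may assume that the simple constituents are absolutely simple. An open subgroup of $\Pi$ fixes their isomorphism classes. The logarithm of the determinant of a constituent is a class in $H^1(X_{\bar s},E)$ with finite Galois orbit. It vanishes as the weights are positive, so the determinant has finite order. Now we apply \cite[Prop.~B.2]{EK24} to $\hp\subset\pi_1^{\text{\'et}}(X)$. It says that an absolutely simple continuous $E$-representation of a closed normal subgroup $N$ of a profinite group, with finite determinant and invariant isomorphism class, extends continuously to an open subgroup containing $N$.
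\end{proof}

\subsection{Proof of Theorem~\ref{thm:fixed}}
Let $\chi$ be the character of $\mathbb L_s$. The implications 2) $\Rightarrow$ 1) $\Rightarrow$ 3) are clear, and 1) $\Rightarrow$ 2) is Lemma~\ref{lem:extend}. As $\chi\in\Ar(s)$, its stabilizer has open image in $G_k$, so 3) $\Rightarrow$ 1) is Proposition~\ref{prop:abelian}.

Let $S$ be a curve. Under 1) the covers in 4) have bounded degree, hence bounded gonality. The stabilizers in $\hG$ of $\chi$ modulo $\ell^n$ are open, and their intersection is the stabilizer of $\chi$. So 4) $\Rightarrow$ 3) is Theorem~\ref{thm:gon}~a). \qed

\subsection{Proof of Theorem~\ref{thm:main}}
We first show that $\TL$ has finitely many points of bounded degree. For this we may replace $S$ by $S_{\Pi_1}$ and $k$ by the field of constants of this curve. Indeed, the new Tate locus is the preimage of the old one, and degrees are multiplied by a bounded factor. So we assume that $\Pi=\Pi_1$.

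Suppose that $s_1,s_2,\ldots\in\TL$ are distinct points of bounded degree. By \eqref{eq:TL} there are $\chi_n\in\Ar(s_n)\setminus\sM_0$. By Lemma~\ref{lem:periodic}, $\chi_n$ is fixed by the whole group $\Pi_{s_n}$. Passing to a subsequence we have $\chi_n\to\chi\in\sM$. By Lemma~\ref{lem:limit} the stabilizer of $\chi$ is accessible, so $\chi\in\sM_0$ by Corollary~\ref{cor:access}. By Lemma~\ref{lem:periodic} again, $\chi$ is fixed by $\Pi$. Thus $T_\chi$ is a finite dimensional continuous representation of $\Pi$.

We have $\chi_n\ne\chi$. Choose $a_n\in E^\times$ with $|a_n|=\|\chi_n-\chi\|$ and put $\tau_n=(\chi_n-\chi)/a_n$. By Lemma~\ref{lem:compact} and \eqref{eq:tangent}, a subsequence of $(\tau_n)$ converges in $\sC$ to a non-zero vector $\tau\in T_\chi$. The group $\Pi_{s_n}$ fixes $\chi_n$ and $\chi$, so it fixes $\tau_n$. By Lemma~\ref{lem:limit} the stabilizer of $\tau$ is accessible. On the other hand, by Proposition~\ref{prop:weights} some element of $\Pi$ has no root of unity among its eigenvalues on $T_\chi$. This contradicts Proposition~\ref{prop:linear}.

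\smallskip

We return to the original $S$. Part i) follows from \eqref{eq:TL} and Lemma~\ref{lem:extend}, applied to the finitely many elements of $\sM_0$. For ii), all but finitely many of the sets $\Ar(s)$ in question equal $\sM_0$, and the others are finite by Corollary~\ref{cor:litt}.

Suppose that iii) fails for some $m$. Then for each $n$ there are a point $s_n$ of degree at most $d$ and $\chi_n\in\sM$, invariant under $\Pi_{s_n}$ modulo $\ell^n$, which is not congruent modulo $\ell^m$ to any element of $\Ar(s_n)$. Passing to a subsequence, $\chi_n\to\chi$ and the $s_n$ are either all equal or all distinct. In the first case $\chi$ is fixed by $\Pi_{s_n}$. In the second case $\chi\in\sM_0$ by Lemma~\ref{lem:limit} and Corollary~\ref{cor:access}. In both cases $\chi\in\Ar(s_n)$, and $\chi_n\equiv\chi$ modulo $\ell^m$ for large $n$. This is a contradiction. \qed

\subsection{Proof of Theorem~\ref{thm:thin}}
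Enumerate the proper open subgroups $H_1,H_2,\ldots$ of $\Pi$. If the theorem fails, there are points $s_n\in\TL\cap S(k)$ such that $\Pi_{s_n}$ lies in none of $H_1,\dots,H_n$. Then $\Pi_{s_n}$ maps onto any given finite continuous quotient of $\Pi$ for large $n$. So every $g\in\Pi_1$ is the limit of a sequence $g_n\in\Pi_{s_n}\cap\Pi_1$.

Choose $\chi_n\in\Ar(s_n)\setminus\sM_0$, and pass to a subsequence with $\chi_n\to\chi$. By Lemma~\ref{lem:periodic} we have $g_n\chi_n=\chi_n$, so $g\chi=\chi$. Thus $\Pi_1$ fixes $\chi$, and $\chi_n\ne\chi$. As above, a subsequence of the normalized differences $\tau_n$ converges to a non-zero $\tau\in T_\chi$. Since $g_n\tau_n=\tau_n$, the vector $\tau$ is fixed by $\Pi_1$. This contradicts Proposition~\ref{prop:weights}. \qed

\subsection{Proof of Corollary~\ref{cor}}
For i) take $E=\Q_\ell$ and $s\notin\TL$. Let $\mathbb V\subset R^ih_*\Q$ be a subvariation of rank $r$. It is polarizable, it has an integral structure, and it is semisimple \cite[4.2.6]{Del71}. The morphism $h$ is defined over a finite extension of $k(s)$, whose Galois group permutes the simple constituents of $R^ih_*\Q_\ell$. So $\mathbb V\otimes\Q_\ell\in\Ar(s)$. Its monodromy orbit is therefore finite. So is the one of $\mathbb V$, which is determined by its character. By \cite[Thm.~1.1]{EK24}, a polarized variation with an integral structure and finite monodromy orbit extends after a finite \'etale base change.

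For ii) let $s\notin\TL$. Via $\iota$, an element of $\Ar(s)$ gives a complex representation of $\pi$ with finite orbit under the mapping class group. By \cite[Thm.~1.2.1]{LL24} such a representation has finite image if its rank is less than $\sqrt{g+1}$. In both cases we conclude by Theorem~\ref{thm:main}. \qed

\appendix

\section{Gonality and return probabilities (after Korevaar)}\label{app:kor}

In this appendix we prove Proposition~\ref{prop:return}. We use Korevaar's inequality \cite{Kor93} in its version for measures, which rests on work of Grigor'yan--Netrusov--Yau, see \cite[Thm.~$A_k$]{Kok14}. All functions are real valued. Recall that the Dirichlet integral $\int|du|^2$ depends only on the conformal structure.

\begin{thm}\label{thm:kor}
There is an absolute constant $C_0$ with the following property. For every non-zero finite Borel measure $\nu$ without atoms on $\P^1(\C)$ and every integer $j\ge0$, there is a $(j+1)$-dimensional space of smooth functions which injects into $L^2(\nu)$ and on which
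\[
\int|du|^2\le\frac{C_0\,j}{\nu(\P^1(\C))}\int u^2\,d\nu .
\]
\end{thm}

\begin{proof}[Proof of Proposition~\ref{prop:return}]
The element $P$ acts on $\ell^2(\Omega)$ as a self-adjoint operator with spectrum in $[0,1]$. The left side of the inequality to be proved is $\tr(P^m)/|\Omega|$. We produce many eigenvalues of $P$ close to $1$.

\smallskip

{\it From the surface to the graph}.

Let $\tilde S$ be the universal cover, so that $S_\Omega=\Gamma\backslash(\tilde S\times\Omega)$. For $\omega\in\Omega$ let $q_\omega\colon\tilde S\to S_\Omega$ be the map $z\mapsto[z,\omega]$. Then $q_{\gamma\omega}(z)=q_\omega(\gamma^{-1}z)$. Fix a conformal metric on $S$ and a relatively compact disc $B\subset\tilde S$ of area $1$. Fix also a connected, relatively compact open set $K\subset\tilde S$ with smooth boundary, which contains $B$ and $\gamma^{-1}B$ for all $\gamma\in\Delta$. These choices do not depend on $\Omega$. For a smooth function $h$ on $S_\Omega$ define $\bar h\in\ell^2(\Omega)$ by
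\[
\bar h(\omega)=\int_Bh\circ q_\omega,\qquad\text{so that}\qquad\bar h(\gamma\omega)=\int_{\gamma^{-1}B}h\circ q_\omega .
\]
The Poincar\'e inequality on $K$ gives a constant $C$, independent of $\Omega$, $\omega$ and $h$, with
\[
\int_B|h\circ q_\omega-\bar h(\omega)|^2+\sum_{\gamma\in\Delta}|\bar h(\gamma\omega)-\bar h(\omega)|^2\le C\int_K|d(h\circ q_\omega)|^2 .
\]
The fibers of $K\times\Omega\to S_\Omega$ have the same cardinalities as those of $K\to S$, and these are bounded. Summing over $\omega$ we get a constant $C_1$, independent of $\Omega$ and $h$, with
\begin{equation}\label{eq:poincare}
\sum_{\omega}\int_B(h\circ q_\omega)^2\le\|\bar h\|^2+C_1\int_{S_\Omega}|dh|^2,\qquad
\langle(1-P)\bar h,\bar h\rangle\le C_1\int_{S_\Omega}|dh|^2 .
\end{equation}

\smallskip

{\it Test functions}.

Let $\varphi\colon S_\Omega\to\P^1(\C)$ be a rational function of degree $e=\gon(S_\Omega)$. Let $\nu$ be the sum over $\omega$ of the push-forwards of the area measure of $B$ under $\varphi\circ q_\omega$. It has no atoms and its mass is $|\Omega|$. Put
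\[
j=\Big\lfloor\frac{|\Omega|}{4C_0C_1em}\Big\rfloor .
\]
Let $u$ lie in the space given by Theorem~\ref{thm:kor}, and put $h=u\circ\varphi$. Then
\[
\sum_\omega\int_B(h\circ q_\omega)^2=\int u^2d\nu,\qquad
C_1\int_{S_\Omega}|dh|^2=C_1e\int|du|^2\le\frac1{4m}\int u^2d\nu .
\]
By \eqref{eq:poincare} we obtain
\[
\|\bar h\|^2\ge\frac34\int u^2d\nu,\qquad\langle(1-P)\bar h,\bar h\rangle\le\frac1{3m}\|\bar h\|^2 .
\]
So $u\mapsto\bar h$ is injective, and by the min-max principle $P$ has at least $j+1$ eigenvalues which are $\ge1-1/(3m)$. All its eigenvalues are non-negative. Hence
\[
\tr(P^m)\ge(j+1)\Big(1-\frac1{3m}\Big)^m\ge\frac23(j+1)\ge\frac{|\Omega|}{6C_0C_1em}.\qedhere
\]
\end{proof}

\section{Weights on the tangent space (after Litt)}\label{app:weights}

In this appendix we prove Proposition~\ref{prop:weights}. For an absolutely simple representation $V$ the tangent space is $H^1(\hp,\End V)$, and the positivity of its weights is the basis of \cite[Sec.~3.2]{Lit21}. We need the statement at reducible points too.

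Let $\chi\in\sM$. In the next paragraph and in Lemma~\ref{lem:nil} we enlarge $E$ so that the distinct simple constituents $V_1,\dots,V_t$ of the semisimple representation with character $\chi$ are absolutely simple. This is harmless, as the new tangent space contains the old one. Let $J$ be the kernel of the surjection $E[\pi]\to\prod_j\End(V_j)$. It is an ideal of finite codimension in a finitely generated algebra. So it is finitely generated, and all $E[\pi]/J^i$ are finite dimensional.

Let $\sF$ be the space of all continuous functions $\hp\to E$, on which $\hp$ acts by right translation. We view its elements as linear forms on $E[\pi]$, and let $\sF_i\subset\sF$ be the annihilator of $J^i$. Then $0=\sF_0\subset\sF_1\subset\cdots$ are finite dimensional subrepresentations. The quotient $Q_i=\sF_{i+1}/\sF_i$ is the part of $\sF/\sF_i$ killed by $J$. In other words, it is the sum of all subrepresentations of $\sF/\sF_i$ isomorphic to one of the $V_j$.

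The following argument is standard in the theory of pseudo-characters, compare \cite{Pro76} and \cite{Tay91}.

\begin{lem}\label{lem:nil}
We have $T_\chi\subset\sF_{2^r}$ and $T_\chi\cap\sF_1=0$. In particular $T_\chi$ is finite dimensional.
\end{lem}

\begin{proof}
Let $\tau\in T_\chi$. By multilinearity, $\chi+\varepsilon\tau$ satisfies \eqref{eq:frob} for arguments in $E[\pi]$. Evaluate at $(x,\dots,x,y)$ with $x,y\in J$. As $\chi(J)=0$, only the $r!$ cycles of length $r+1$ contribute, and we get $\tau(x^ry)=0$. Since $\tau$ is central, $I=\{z\in J\mid\tau(zJ)=0\}$ is a two-sided ideal. The non-unital algebra $J/I$ satisfies $x^r=0$. By the Nagata--Higman theorem \cite{Hig56}, in characteristic zero this implies $(J/I)^{2^r-1}=0$. So $\tau(J^{2^r})=0$.

If $\tau\in\sF_1$, it is a central linear form on $\prod_j\End(V_j)$. For an idempotent $e$ of this algebra put $a=\chi(e)+\varepsilon\tau(e)$. Evaluating \eqref{eq:frob} at $(e,\dots,e)$ gives $a(a-1)\cdots(a-r)=0$. This polynomial has simple roots, so $\tau(e)=0$. Hence $\tau=0$.
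\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weights}]
Let $s$ be a closed point. Choose a finite extension $K$ of $k(s)$ and a point $x\in X_s(K)$. We discard the finitely many primes $p$ above which $X_s$, its compactification with the boundary divisor, or the point $x$ fail to have good reduction. We also discard $\ell$ and the primes dividing the order of $\GL_r$ over the residue field of the original field $E$. None of this depends on $\chi$. For the remaining $p$, every continuous representation $\hp\to\GL_r(\sO)$ factors through the maximal prime-to-$p$ quotient $\hp^{(p')}$.

Let $\sigma\in\Pi_s$ be a Frobenius element above such a $p$, and let $\chi$ be fixed by a power of $\sigma$. The assertion does not change if we pass to a higher power. So we replace $\sigma$ by a power which lies in $\Gal(\bar k/K)$ and fixes the isomorphism class of each $V_j$. It lifts the geometric Frobenius of a finite field $\mathbb F_q$. Let $(Y,y)$ be the reduction of $(X_s,x)$ over $\mathbb F_q$, and put $\overline Y=Y\otimes\overline{\mathbb F}_q$. Through the base point $x$, the element $\sigma$ acts on $\hp$, and so on $\sF$. The specialization isomorphism
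\[
\hp^{(p')}\cong\pi_1^{\text{\'et}}(\overline Y,y)^{(p')}
\]
of \cite[XIII]{SGA1} is compatible with $\sigma$.

Thus each $V_j$ is a simple lisse sheaf on $\overline Y$ which admits a Weil structure. By Lafforgue's theorem \cite[Prop.~VII.7]{Laf02}, \cite[Thm.~1.6]{Del12}, together with \cite[1.3.4]{Del80}, we can scale this structure so that it is $\iota$-pure of weight $0$. This makes $V_j$ a representation of $\hp\rtimes\sigma^\Z$ on which $\sigma$ has weight $0$. The extension of representations defined by a continuous $1$-cocycle with values in $\Hom(V_j,V_{j'})$ again factors through $\hp^{(p')}$. So
\[
H^1(\hp,\Hom(V_j,V_{j'}))=H^1(\overline Y,\Hom(V_j,V_{j'})).
\]
As $Y$ is smooth, this space has $\iota$-weights $\ge1$ by \cite[3.3.5, 3.3.10]{Del80}.

The description of the $Q_i$ as sums of subrepresentations shows, by induction, that $\sigma$ preserves each $\sF_i$. Write $Q_i=\bigoplus_jV_j\otimes W_{i,j}$ with $W_{i,j}=\Hom_{\hp}(V_j,Q_i)$. Evaluation at $1\in\hp$ identifies $W_{0,j}$ with $V_j^\vee$, which has weight $0$. For $i\ge1$ the exact sequence
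\[
0\to Q_{i-1}\to\sF_{i+1}/\sF_{i-1}\to Q_i\to0
\]
yields a $\sigma$-equivariant connecting map
\[
W_{i,j}\to H^1(\hp,\Hom(V_j,Q_{i-1}))=\bigoplus_{j'}H^1(\hp,\Hom(V_j,V_{j'}))\otimes W_{i-1,j'} .
\]
It is injective, because every copy of $V_j$ in $\sF/\sF_{i-1}$ lies in $Q_{i-1}$. By induction $Q_i$ has weights $\ge i$. By Lemma~\ref{lem:nil}, $T_\chi$ embeds $\sigma$-equivariantly into $\sF_{2^r}/\sF_1$. So its weights are $\ge1$, which finishes the proof.
\end{proof}

\end{document}
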